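\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}

\title{Efficient Inference up to the Information-Percolation Bound\\ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Independent labels sit on the vertices of a graph or hypergraph, and each edge reports a noisy function of its labels. The information-percolation bound of Abbe--Boix and Polyanskiy--Wu controls posterior correlations by a bond percolation in which each edge is open with the contraction coefficient of its channel. We show that the same percolation governs the complexity of computing the posterior. If its clusters have exponential tails and the likelihood ratios are bounded, then Glauber dynamics, with the observations added one at a time, samples the posterior in total variation in polynomial time. This holds on every graph, with no condition on degrees or cycles. For arbitrary channels, a deterministic recursion computes each marginal with an error controlled by the tail of the cluster size, which gives polynomial-time sampling and counting at bounded degree. Conversely, immediately above the percolation threshold there are synchronization problems over $\ZZ_2\times\ZZ_2$ that are as hard as learning parity with noise. Assuming that problem is hard, the percolation threshold is the exact computational threshold for channels of a given contraction coefficient, both on $\ZZ^d$ and on graphs of a given maximum degree.
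\end{abstract}

\section{Introduction}

{\bf The model.} Each vertex $v$ of a graph or hypergraph $G$ carries a hidden label $X_v$ from a finite alphabet, and the labels are independent. Each edge $e$ passes its labels through a channel and reports the output $Y_e$. Group synchronization, block models, spiked matrix models and planted constraint satisfaction problems all have this form. Section \ref{sec:model} gives the definitions.

As a running example, let $G$ have maximum degree $\Delta$, let the labels be uniform signs, and let $Y_{uv}$ equal $X_uX_v$ with probability $(1+\delta)/2$ and $-X_uX_v$ otherwise. The posterior is then the Ising spin glass on $G$ on the Nishimori line.\\

\noindent
{\bf The problem.} Abbe and Boix \cite{AB}, and concurrently Polyanskiy and Wu \cite{PW18}, bounded the information between two labels by a connection probability in a bond percolation on $G$. In the running example edges are open with probability $\delta^2$, so correlations decay on average when $(\Delta-1)\delta^2<1$. This is sharp on trees \cite{EKPS}. Abbe and Boix observed that their condition is much weaker than the worst-case conditions for correlation decay, and suggested developing the connection.

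The main consequence of worst-case correlation decay is algorithmic. It yields polynomial-time sampling and counting, and for antiferromagnetic two-spin systems it marks the exact onset of hardness \cite{Wei,SS}. We ask whether information percolation plays this role for data drawn from the model. Can the posterior be computed throughout the subcritical regime, on every graph? Is this the largest regime in which such a guarantee is possible?\\

\noindent
{\bf Known techniques.} The existing approaches need either much weaker channels or a special graph.
\begin{itemize}
\item (i) {\bf Worst-case correlation decay.} Dobrushin's condition \cite{Dob}, Weitz's recursion \cite{Wei} and their refinements work for every value of $Y$. In the running example they cannot pass $(\Delta-1)\delta=1$, beyond which approximate counting for $Y\equiv-1$ is intractable unless $\mathrm{NP}=\mathrm{RP}$ \cite{SS}. They reach $\delta$ of order $1/\Delta$, whereas percolation reaches order $1/\sqrt\Delta$.

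\item (ii) {\bf Exact inference in a ball.} This is effective on amenable graphs \cite{EM}. Sampling in total variation, however, calls for marginals of inverse polynomial accuracy, and hence for balls of logarithmic radius. In general such a ball is the whole graph.

\item (iii) {\bf Spectral conditions.} Glauber dynamics for an Ising model mixes quickly when the interaction matrix has small spectral width \cite{EKZ}. This exploits the cancellation of random signs, and has been adapted to sparse random graphs \cite{LMRW}. It stops a constant factor short of the threshold.

\item (iv) {\bf Mean-field models.} Recent algorithms reach sharp thresholds on the complete graph \cite{DHMR,Li} and on random regular graphs \cite{BHL,SA}. These results concern particular ensembles of graphs.
\end{itemize}

{\bf This paper.} We answer both questions positively, the second under a standard hardness assumption. Open each edge $e$ with probability $\eta_e$, the contraction coefficient of its channel, and let $\cC_v$ be the cluster of $v$.
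\begin{itemize}
\item {\bf Algorithms below the threshold.} For each $k$ we give an explicit estimate $\widehat\mu_v$ of the posterior marginal $\mu_v$, computable in time exponential in $k$ at bounded degree, with
\begin{equation}\label{eq:intro}
\EE\,D(\mu_v\,\|\,\widehat\mu_v)\le O(k)\cdot\PP(|\cC_v|>k).
\end{equation}
The recursion processes one edge at a time, as in the inductive proofs of \cite{AB,PW18}. The two branches of that induction return estimates that need not agree, and we reconcile them by a geometric mean with weights $1-\eta_e$ and $\eta_e$.

For bounded likelihood ratios we also remove the degree bound, using annealed Glauber dynamics (Theorem \ref{thm:glauber}). The idea is to treat the future state of the chain as a distant boundary condition, and to bound its information about the present by percolation. The obstacle is that the chain depends on the observations. We show that deleting all the observations at one vertex costs only a constant factor in time and a small relative error in information, however many observations there are.

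\item {\bf Hardness above the threshold.} For every $\eta>1/(\Delta-1)$ on graphs of maximum degree $\Delta$, and every $\eta>p_c(\ZZ^d)$ on the lattice, there are channels with $\eta_e\le\eta$ for which posterior sampling is as hard as learning parity with noise (Theorem \ref{thm:hard}). Together with \eqref{eq:intro}, this is a Bayesian counterpart of the computational phase transition of \cite{Wei,SS}.
\end{itemize}

\section{Model}\label{sec:model}

Fix an alphabet $\cX$ of size $q\ge2$ and an integer $r\ge2$. Logarithms are natural, $D$ is the Kullback--Leibler divergence, and $I$ is the corresponding mutual information.
\begin{itemize}
\item $G=(V,E)$ has $n$ vertices and $m$ edges, listed in a fixed order. An edge is a set of between $2$ and $r$ vertices. The maximum degree is $\Delta$.
\item $\pi=\prod_v\pi_v$ is a product measure on $\cX^V$.
\item Each edge has a channel $W_e$ with input alphabet $\cX^e$ and an arbitrary output space. Let $\rho_e$ be the output law for a uniform input, and let $\ell_e(y\mid x)$ be the density of $W_e(\cdot\mid x)$ with respect to $\rho_e$. Thus $0\le\ell_e\le q^r$.
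\end{itemize}

\begin{definition}[Instance and posterior]
An instance $(X,Y)$ is generated by drawing $X\sim\pi$ and then drawing $Y_e\sim W_e(\cdot\mid X_e)$ independently, where $X_e=(X_v)_{v\in e}$. For $F\subseteq E$, the posterior given $Y_F$ is
\[
\mu^F(x)\propto\pi(x)\prod_{e\in F}\ell_e(Y_e\mid x_e),
\]
and $\mu^F_A$ is its marginal on $A\subseteq V$. The normalizing constant of $\mu^E$ is the partition function $\mathcal Z(Y)$.
\end{definition}

Side information about individual vertices is included, since conditioning on it gives another product prior.

\begin{definition}[Sampler]
An $\varepsilon$-sampler receives $G$, $\pi$, the channels and $Y$, and outputs a labelling whose conditional law $Q_Y$ satisfies $\EE\,\TV(Q_Y,\mu^E)\le\varepsilon$.
\end{definition}

Running times count arithmetic operations, real powers and evaluations of likelihoods. Finite precision is discussed in Section \ref{sec:future}.

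\section{Main Results}

\subsection{Contraction coefficients}
The contraction coefficient $\eta_e$ is the least number such that
\begin{equation}\label{eq:sdpi}
D(PW_e\,\|\,QW_e)\le\eta_eD(P\,\|\,Q)
\end{equation}
for all input laws $P,Q$. It equals the corresponding coefficient for the $\chi^2$-divergence \cite{AG,PW17}. For the symmetric binary channels of \cite{AB} it is the open probability used there. Our results remain true when the $\eta_e$ are replaced by upper bounds, and we assume that such bounds are supplied with the channels.

\subsection{Bond percolation}
Open each edge $e$ independently with probability $\eta_e$, and let $\cC_v$ be the set of vertices joined to $v$ by open edges.

\begin{definition}
The model is $c$-subcritical if $\PP(|\cC_v|>k)\le c^{-1}e^{-ck}$ for all $v$ and $k$.
\end{definition}

Each of the following implies this property, with $c>0$ independent of the size of $G$:
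\begin{enumerate}
\item[(a)] $\sum_{e\ni v}(|e|-1)\eta_e\le\lambda$ for all $v$, where $\lambda<1$;
\item[(b)] $r=2$ and $\eta_e\le\eta$ for all $e$, where $(\Delta-1)\eta<1$;
\item[(c)] $G$ is a subgraph of $\ZZ^d$ and $\eta_e\le\eta$ for all $e$, where $\eta<p_c(\ZZ^d)$.
\end{enumerate}
The first two follow by comparison with a subcritical branching process. The third is the exponential decay of the subcritical cluster size \cite[Chapter 6]{Gri}.

\subsection{An algorithmic information-percolation bound}

\begin{theorem}\label{thm:marginal}
For every model, vertex $v$ and integer $k\ge1$, a deterministic algorithm computes in time $(2q\Delta)^{O(rk)}$ a law $\widehat\mu_v$ on $\cX$ such that
\[
\EE\,D(\mu^E_v\,\|\,\widehat\mu_v)\le rk\log q\cdot\PP(|\cC_v|>k).
\]
\end{theorem}

\begin{corollary}\label{cor:sample}
Every $c$-subcritical model has an $\varepsilon$-sampler with running time $(n/\varepsilon)^{C\log(2\Delta)}$, where $C=C(q,r,c)$. In the same time one can estimate $\mathcal Z(Y)$ within a factor $1\pm\varepsilon$, with probability at least $1-\varepsilon$ over $Y$ and the algorithm.
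\end{corollary}

\subsection{Polynomial time without a degree bound}
A Glauber step for a measure $\mu$ picks a uniform vertex and resamples its label from $\mu$, conditionally on the other labels.

\begin{definition}[Annealed Glauber dynamics]
Let $F_i$ consist of the first $i$ edges. Start from a sample of $\pi$. For $i=1,\dots,m$, perform $nT$ Glauber steps for $\mu^{F_i}$. Output the final state.
\end{definition}

\begin{theorem}\label{thm:glauber}
Suppose that the model is $c$-subcritical, that $\pi$ has full support, that $\ell_e\ge w>0$ for all $e$, and that $\sum_{e\ni v}\eta_e\le\Lambda$ for all $v$. There is $C=C(q,r,c,w,\Lambda)$ such that annealed Glauber dynamics is an $\varepsilon$-sampler for every integer $T\ge(2m/\varepsilon)^C$.
\end{theorem}

On a simple graph the condition involving $\Lambda$ is automatic, because $\sum_{e\ni v}\eta_e\le\EE|\cC_v|$.

\subsection{Hardness above the percolation threshold}
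In learning parity with noise (LPN), one must recover $s\in\ZZ_2^N$ from independent samples $(a_i,\langle a_i,s\rangle+z_i)$. Here $a_i$ is uniform in $\ZZ_2^N$ and $z_i$ is Bernoulli$(1/10)$. It is a standard assumption that no polynomial-time algorithm succeeds with constant probability \cite{BFKL}.

\begin{theorem}\label{thm:hard}
Fix a rational $\eta\in(0,1)$. Let $\cG$ be either the class of graphs of maximum degree at most $\Delta$, where $(\Delta-1)\eta>1$, or the class of rectangular boxes in $\ZZ^d$, where $\eta>p_c(\ZZ^d)$. Consider the models on $G\in\cG$ with uniform labels in $\ZZ_2\times\ZZ_2$ and with channels that depend only on $X_u-X_v$ and satisfy $\eta_e\le\eta$. If these models have a polynomial-time $\frac12$-sampler, then LPN can be solved from $N^3$ samples in polynomial time with probability $\frac12-o(1)$.
\end{theorem}

\section{Applications}

Contraction coefficients are easy to compute, since they are attained on pairs of inputs \cite{OP}:
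\begin{equation}\label{eq:pairs}
\eta_e=\max_{x,x'}\ \sup_{0<\beta<1}\ \beta(1-\beta)\int\frac{(\ell_e(y\mid x)-\ell_e(y\mid x'))^2}{\beta\ell_e(y\mid x)+(1-\beta)\ell_e(y\mid x')}\,d\rho_e(y).
\end{equation}
Table \ref{tab} lists some consequences. Each inequality is required to hold with a fixed margin.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Model}&\textbf{Graph}&\textbf{Polynomial-time regime}\\\hline
Running example&any, maximum degree $\Delta$&$(\Delta-1)\delta^2<1$\\\hline
Running example&subgraph of $\ZZ^d$&$\delta^2<p_c(\ZZ^d)$\\\hline
Group of order $q$, with outliers&any, fixed maximum degree $\Delta$&$(\Delta-1)qp^2<2+(q-2)p$\\\hline
Spiked Wigner&any profile $\lambda_{uv}=o(1/\log n)$&$\max_u\sum_v\lambda_{uv}<1$\\\hline
Planted $r$-SAT&any, fixed maximum degree $\Delta$&$(r-1)\Delta<2^r-1$\\\hline
\end{tabular}
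\caption{Regimes in which the posterior can be sampled in polynomial time}
\label{tab}
\end{table}

\subsection{Group Synchronization}
Let the labels lie in a group of order $q$. Let $Y_{uv}$ equal $X_uX_v^{-1}$ with probability $p$, and be uniform otherwise. The running example is the case $q=2$, $p=\delta$.

\begin{example}
Put $\eta=qp^2/(2+(q-2)p)$. The posterior can be sampled in polynomial time on all graphs of maximum degree $\Delta$ if $(\Delta-1)\eta<1$, and on all subgraphs of $\ZZ^d$ if $\eta<p_c(\ZZ^d)$.
\end{example}
\begin{proof}
The expression in \eqref{eq:pairs} is concave in $\beta$, and here it is symmetric about $\beta=1/2$, where it equals $\eta$. Apply Corollary \ref{cor:sample}.
\end{proof}

\subsection{Spiked Wigner and Block Models with Arbitrary Geometry}

\begin{example}
Let $Y_{uv}=\sqrt{\lambda_{uv}}X_uX_v+g_{uv}$, with uniform signs $X_v$ and independent standard Gaussians $g_{uv}$. Suppose that $\max\lambda_{uv}=o(1/\log n)$ and that $\sum_v\lambda_{uv}\le\lambda<1$ for all $u$. Then annealed Glauber dynamics reaches any inverse polynomial accuracy in polynomial time.
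\end{example}
\begin{proof}
Here $\eta_{uv}=\EE\tanh^2(\lambda_{uv}+\sqrt{\lambda_{uv}}g)\le\lambda_{uv}$. Replace every output with $\sqrt{\lambda_{uv}}|Y_{uv}|>1$ by an erasure symbol. This does not increase $\eta_{uv}$, and it makes the likelihoods bounded below. With probability $1-n^{-\omega(1)}$ no output is replaced, and then the posteriors are unchanged. Apply Theorem \ref{thm:glauber}.
\end{proof}

For $\lambda_{uv}=\beta^2/n$ with $\beta<1$, this model and the Sherrington--Kirkpatrick model are mutually contiguous, as follows from \cite{ALR}. So the example also rederives polynomial-time sampling for the latter throughout its high-temperature phase, a recent result (see \cite{DHMR,Li}).

\begin{example}
Join $u$ and $v$ with probability $a_{uv}$ if $X_u=X_v$, and $b_{uv}$ otherwise. Suppose that these probabilities are at most $1/2$ and within a constant factor of each other. The posterior can be sampled in polynomial time if
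\[
\max_u\sum_v\Big(\sqrt{a_{uv}(1-b_{uv})}-\sqrt{b_{uv}(1-a_{uv})}\Big)^2\le\lambda<1.
\]
\end{example}
\begin{proof}
By \eqref{eq:pairs} the summand is $\eta_{uv}$. Apply Theorem \ref{thm:glauber}.
\end{proof}

\subsection{Planted Satisfiability}
Take uniform Boolean labels on any $r$-uniform hypergraph, and place on each edge a uniformly random clause satisfied by $X$. The posterior is uniform over the solutions of the formula. By \eqref{eq:pairs}, $\eta_e=1/(2^r-1)$. Corollary \ref{cor:sample} therefore samples and approximately counts solutions when $(r-1)\Delta<2^r-1$. With worst-case signs, approximate counting is already hard for $\Delta$ of order $2^{r/2}$ \cite{BGGGS}.

\section{Additional results and future directions}\label{sec:future}

The algorithm of Theorem \ref{thm:marginal} is local. In a subcritical model of bounded degree it computes a marginal to accuracy $\varepsilon$ in time polynomial in $1/\varepsilon$, whatever the size of the graph.

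The algorithm also tolerates rounding. Lemma \ref{lem:pool} allows arbitrary input estimates. Hence, if each call returns a law that is pointwise at least $e^{-\xi}$ times the prescribed one, the error grows by at most $\xi$ per level of the recursion. This can be arranged by mixing with a small multiple of the uniform law and then rounding, with a number of bits polynomial in $k$ and $\log(1/\xi)$.

The results have three limitations. First, Theorem \ref{thm:hard} shows that the threshold is sharp over all channels with a given contraction coefficient. Particular channels remain tractable beyond it, and we do not know whether the running example is ever hard. Second, Theorem \ref{thm:glauber} concerns annealing, and does not bound the mixing time from an arbitrary initial state. Third, with both unbounded degrees and hard constraints we obtain only the quasi-polynomial bound of Corollary \ref{cor:sample}.

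\section{Proofs of Theorems \ref{thm:marginal}, \ref{thm:glauber} and \ref{thm:hard}}

\subsection{Proofs of Theorem \ref{thm:marginal} and Corollary \ref{cor:sample}}

Let $A\subseteq V$, let $e$ be an edge, and write $\eta=\eta_e$. Given a law $R$ on $\cX^A$ and a law $S$ on $\cX^{A\cup e}$, define their pool on $\cX^{A\cup e}$ by
\begin{equation}\label{eq:pool}
Q(x)\propto R(x_A)^{1-\eta}\,S_A(x_A)^{\eta}\,S(x\mid x_A),
\end{equation}
with $Q(x)=0$ when $R(x_A)S_A(x_A)=0$. The marginal $Q_A$ is a logarithmic opinion pool, and \eqref{eq:holder} below is a known property of such pools \cite{Hes}. For any law $P$ on $\cX^{A\cup e}$, write $P^y$ for the conditional law of $X_A$ given $Y_e=y$ when $X_{A\cup e}\sim P$.

\begin{lemma}\label{lem:pool}
Suppose that $P_A\ll R$ and $P\ll S$. If $X_{A\cup e}\sim P$, then
\[
\EE\,D(P^{Y_e}\,\|\,Q^{Y_e})\le(1-\eta)D(P_A\,\|\,R)+\eta D(P\,\|\,S).
\]
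\end{lemma}
\begin{proof}
By H\"older's inequality the normalizing constant in \eqref{eq:pool} is at most $1$. Hence
\begin{equation}\label{eq:holder}
D(P_A\|Q_A)\le(1-\eta)D(P_A\|R)+\eta D(P_A\|S_A).
\end{equation}
By the chain rule, the left side of the lemma is at most the divergence between the laws of $(X_A,Y_e)$ under $P$ and under $Q$. Expand this divergence by conditioning on $X_A$, and apply \eqref{eq:sdpi} to the conditional laws. It is at most
\[
D(P_A\|Q_A)+\eta\,\EE\,D\big(P(\cdot\mid X_A)\,\|\,S(\cdot\mid X_A)\big).
\]
Now use \eqref{eq:holder} and the chain rule for $D(P\|S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marginal}]
Define a law $\Est(A,F,j)$ on $\cX^A$, which depends only on $Y_F$, as follows.
\begin{enumerate}
\item If $j=0$, or if no edge of $F$ meets $A$, return $\pi_A$.
\item Otherwise let $e$ be the first edge of $F$ that meets $A$, and compute $R=\Est(A,F\setminus e,j)$.
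\item If $e\subseteq A$, put $Q=R$. Otherwise compute $S=\Est(A\cup e,F\setminus e,j-1)$ and define $Q$ by \eqref{eq:pool}.
\item Return $Q^{Y_e}$.
\end{enumerate}
If a normalizing constant vanishes, return the uniform law. We take $\widehat\mu_v=\Est(\{v\},E,k)$.

Let $d(A,F,j)=\EE\,D(\mu^F_A\,\|\,\Est(A,F,j))$. Condition on $Y_{F\setminus e}$. This fixes $R$, $S$ and $P=\mu^{F\setminus e}_{A\cup e}$, and we have $P^{Y_e}=\mu^F_A$. For $e\not\subseteq A$, Lemma \ref{lem:pool} gives
\begin{equation}\label{eq:rec}
d(A,F,j)\le(1-\eta_e)\,d(A,F\setminus e,j)+\eta_e\,d(A\cup e,F\setminus e,j-1).
\end{equation}
The errors on the right are finite by induction, so the absolute continuity in the lemma holds almost surely. For $e\subseteq A$, the chain rule gives $d(A,F,j)\le d(A,F\setminus e,j)$.

Every set $A$ in the recursion has $|A|\le1+(r-1)k\le rk$. If no edge of $F$ meets $A$, then $d(A,F,j)=0$. If $j=0$, then $d(A,F,0)=I(X_A;Y_F)\le rk\log q$.

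The weights in \eqref{eq:rec} are the transition probabilities of an exploration of $\cC_v$, in which $j$ decreases whenever an open edge enlarges $A$. The exploration reaches $j=0$ only if $|\cC_v|>k$. Iterating \eqref{eq:rec} proves the error bound.

Along any branch, each removed edge meets the final set $A$. So the depth is at most $h=rk\Delta$. A call is specified by a binary word of length at most $h$ with at most $k$ ones, so there are at most $(h+1)(3r\Delta)^k$ calls. Each call handles tables of size at most $q^{rk}$. This gives the running time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sample}]
Identify $V$ with $\{1,\dots,n\}$. Conditioning on $X_1,\dots,X_{v-1}$ replaces their priors by point masses, and leaves the channels and the percolation unchanged. Sample the labels in order, applying Theorem \ref{thm:marginal} to this conditioned model at step $v$. By the chain rule, the output law satisfies
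\[
\EE\,D(\mu^E\,\|\,Q_Y)\le rk\log q\sum_v\PP(|\cC_v|>k).
\]
For a suitable $k=O(\log(n/\varepsilon))$, Pinsker's inequality gives $\EE\,\TV(Q_Y,\mu^E)\le\varepsilon^2/2$.

The algorithm also knows the probability $Q_Y(x)$ of its output $x$. It can therefore compute
\[
\widehat{\mathcal Z}=\frac{\pi(x)\prod_e\ell_e(Y_e\mid x_e)}{Q_Y(x)}=\mathcal Z(Y)\,\frac{\mu^E(x)}{Q_Y(x)}.
\]
Then $\EE|\widehat{\mathcal Z}/\mathcal Z-1|\le2\,\EE\,\TV(Q_Y,\mu^E)\le\varepsilon^2$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:glauber}}

\paragraph{Proof overview.}
Adding one observation tilts the posterior by a function of at most $r$ labels. So it is enough to show that such functions relax at a polynomial rate, on average over $Y$. Reductions of annealing to weak relaxation estimates appear in \cite{HMRW}, and samplers that insert edges one at a time in \cite{Eft}.

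We measure relaxation by the information that the future state holds about noisy copies of a few present labels. The noise keeps probabilities away from zero, which makes this information comparable to a variance. After setting up these notions, we (1) compare the dynamics of two measures, (2) reduce a list of vertices to single vertices, (3) delete the edges at a vertex, and (4) run the percolation exploration.

\paragraph{Noisy copies.}
A noisy copy of a label equals that label with probability $1-\kappa$, and is uniform otherwise. Different copies use independent noise. Write
\[
\tau_e=\ell_e-1,\qquad\gamma_e=\int\max_x\tau_e(y\mid x)^2\,d\rho_e(y).
\]

\begin{lemma}\label{lem:soft}
We have $\gamma_e\le q^{2r}\eta_e$. Moreover, there is $C_0=C_0(q,r,w)\ge2$ such that, if $\kappa\le1/C_0$, then $Y_e$ can be generated by applying to noisy copies of the labels in $e$ a channel with contraction coefficient at most $\eta'_e=\min\{1,(1+C_0\kappa)\eta_e\}$.
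\end{lemma}
\begin{proof}
Drop the index $e$, and view $\ell(y\mid\cdot)$ as a vector indexed by $\cX^e$. The $\chi^2$ form of the contraction coefficient is
\begin{equation}\label{eq:chi}
\sup_{Q,h}\int\frac{\langle h,\ell\rangle^2}{\langle Q,\ell\rangle}\,d\rho,
\end{equation}
where $Q$ is a positive probability vector, $\sum_xh(x)=0$ and $\sum_xh(x)^2/Q(x)=1$. These constraints give $\|h\|_1\le1$ and $\langle h,\ell\rangle=\langle h,\tau\rangle$. Take $Q$ uniform and $h$ proportional to $\mathbf 1_x-Q$. This gives $\int\tau(y\mid x)^2d\rho\le q^r\eta$, and summing over $x$ proves the first claim.

Let $\mathsf N$ be the transition matrix of the noise on $\cX^e$. Its inverse fixes constants and is within $O(\kappa)$ of the identity. So $\ell'=\mathsf N^{-1}\ell$ satisfies $|\ell'-\ell|\le O(\kappa)\max_x|\tau|$. For small $\kappa$ it is positive, and each of its coordinates integrates to $1$. Hence it defines a channel with $\mathsf N\ell'=\ell$. Since $\ell\ge w$,
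\[
\frac{\langle h,\ell'\rangle^2}{\langle Q,\ell'\rangle}\le\frac{\langle h,\ell\rangle^2}{\langle Q,\ell\rangle}+O(\kappa)\max_x\tau^2.
\]
Integrate, and use \eqref{eq:chi} and the first claim.
\end{proof}

Choose an integer $k\ge1$ with
\begin{equation}\label{eq:k}
rk(2\Lambda+1)\sqrt{2c^{-1}e^{-ck}}\le\tfrac18.
\end{equation}
Then choose $\kappa\in(0,1/C_0]$ with $C_0\kappa k\Lambda\le c^{-1}e^{-ck}$. Let $\PP'$ denote percolation with parameters $\eta'_e$. The event $|\cC_v|>k$ is decided by examining the edges at no more than $k$ vertices. Coupling the two explorations therefore gives
\begin{equation}\label{eq:prime}
\PP'(|\cC_v|>k)\le2c^{-1}e^{-ck},\qquad\text{and also}\qquad\sum_{e\ni v}\eta'_e\le2\Lambda.
\end{equation}
From now on $C$ denotes a constant that depends only on $q,r,c,w,\Lambda$ and may change from line to line.

\paragraph{The dynamics.}
Let $\mu$ have full support on $\cX^V$. Let $E_u$ be conditional expectation under $\mu$ given all labels except $X_u$. Define
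\[
\cL=\sum_u(\mathrm{Id}-E_u),\qquad\cE_\mu(f)=\sum_u\int(f-E_uf)^2d\mu,\qquad K^\mu_T=(\mathrm{Id}+T\cL)^{-1/2}.
\]
The operator $K^\mu_T$ is a Markov kernel reversible for $\mu$. It runs continuous-time Glauber dynamics for time $T\Gamma$, where $\Gamma$ has the Gamma law with shape $1/2$. By the spectral theorem,
\begin{equation}\label{eq:energy}
\cE_\mu(K^\mu_Tf)\le\Var_\mu(f)/T.
\end{equation}

Let $H$ be a Markov kernel reversible for $\mu$. A \emph{flow} for $H$ is a linear map $f\mapsto Gf=(G_uf)_{u\in V}$ such that
\[
f-Hf=\sum_uG_uf,\qquad E_uG_uf=0.
\]
Write $|Gf|^2=\sum_u(G_uf)^2$. Flows are the dual description of the $H_{-1}$ norm of \cite{KV}. The kernel $K=K_T^\mu$ has the flow $G_u=(\mathrm{Id}-E_u)\cL^{-1}(\mathrm{Id}-K)$. Since $(1-(1+T\lambda)^{-1/2})^2/\lambda\le T/(1+T\lambda)$ for $\lambda>0$, this flow satisfies
\begin{equation}\label{eq:flow}
\int|Gf|^2d\mu\le T\Var_\mu(K_T^\mu f).
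\end{equation}

Let $L$ be a list of $s$ vertices, with repetitions allowed. Let $Z_L$ consist of one noisy copy for each entry, and put $p_a(x)=\PP(Z_L=a\mid X=x)\ge(\kappa/q)^s$. For $X\sim\mu$ and $X'\sim K_T^\mu(X,\cdot)$, define $j_T(L,\mu)=I(Z_L;X')$. Then set
\[
J_T(L,F)=\EE\,j_T(L,\mu^F),\qquad\Theta(T)=\sup J_T((v),F)\le\log q.
\]
The supremum is over all vertices $v$, all $F\subseteq E$ and all product priors of full support. For the empty list, $J_T=0$.

By reversibility, $\PP(Z_L=a\mid X')=K^\mu_Tp_a(X')$. Let $f$ depend only on the labels in $L$, with $|f|\le1$. Inverting the noise gives $f=\sum_ac_ap_a$ with $|c_a|\le3^s$. So Pinsker's inequality yields
\begin{equation}\label{eq:pinsker}
\Var_\mu(K_T^\mu f)\le C^sj_T(L,\mu).
\end{equation}
If also $f\ge(\kappa/q)^s$, then the logarithm is $(q/\kappa)^s$-Lipschitz on the range of $K_T^\mu f$. In that case \eqref{eq:energy} and \eqref{eq:pinsker} give
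\begin{equation}\label{eq:test}
\cE_\mu(K_T^\mu\log K_T^\mu f)\le C^sj_T(L,\mu)/T.
\end{equation}

\paragraph{(1) Comparing two dynamics.}

\begin{lemma}\label{lem:compare}
Let $H$ be reversible for $\mu$, with flow $G$. Let $\ell>0$ and $\nu=\ell\mu/\mu(\ell)$. Draw $X\sim\nu$. Given $X$, draw independently a variable $Z$ with $\PP(Z=a\mid X)=p_a(X)$ and a state $X''\sim H(X,\cdot)$. If functions $\varphi_a$ satisfy $\sum_a\nu(p_a)e^{\varphi_a}\le1$ pointwise, then
\[
\EE\,\varphi_Z(X)\le I(Z;X'')+\sum_a\cE_\nu(\varphi_a)^{1/2}\left(\frac1{\mu(\ell)}\int\frac{|G(p_a\ell)|^2}{\ell}\,d\mu\right)^{1/2}.
\]
\end{lemma}
\begin{proof}
The numbers $\nu(p_a)e^{\varphi_a(X'')}$ form a subprobability vector. Comparing it with the conditional law of $Z$ given $X''$ gives $\EE\,\varphi_Z(X'')\le I(Z;X'')$, the variational bound of \cite{BA}. By reversibility,
\[
\EE\,\varphi_Z(X)-\EE\,\varphi_Z(X'')=\frac1{\mu(\ell)}\sum_a\int\varphi_a\,(\mathrm{Id}-H)(p_a\ell)\,d\mu=\sum_a\sum_u\int\varphi_a\,\frac{G_u(p_a\ell)}{\ell}\,d\nu.
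\]
Under $\nu$, the function $G_u(p_a\ell)/\ell$ has mean zero given the labels other than $X_u$. In the $u$-th term we may therefore subtract from $\varphi_a$ its conditional mean under $\nu$ given those labels. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\paragraph{(2) Reducing a list to single vertices.}

\begin{lemma}\label{lem:split}
For $T\ge t\ge1$ and a list $L$ of length $s\ge1$,
\[
J_T(L,F)\le(2s+C^st/T)\,\Theta(t).
\]
In particular, $J_T(L,F)\le C^s\Theta(t)$.
\end{lemma}
\begin{proof}
Fix $Y_F$. Write $\mu=\mu^F$, $K=K_T^\mu$ and $L=(u_1,\dots,u_s)$. By the chain rule,
\[
j_T(L,\mu)=\sum_iI(Z_i;X'\mid Z_{<i}).
\]
Fix $i$. Let $p_a$ and $p_b$ be the likelihoods of $Z_i=a$ and of $Z_{<i}=b$. Put
\[
\mu_b=\frac{p_b\mu}{\mu(p_b)},\qquad\varphi_{ab}=K\log\frac{K(p_ap_b)}{\mu_b(p_a)\,Kp_b}.
\]
The $i$-th term of the chain rule equals $\EE\,\varphi_{Z_iZ_{<i}}(X)$. Jensen's inequality gives $\sum_a\mu_b(p_a)e^{\varphi_{ab}}\le1$.

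Each term of $\cE_\mu(f)$ is the minimum of $\int(f-g)^2d\mu$ over functions $g$ that do not depend on one coordinate. It is therefore monotone in the measure. Since $\mu(p_b)\mu_b\le\mu$, this and \eqref{eq:test} give
\[
\mu(p_b)\,\cE_{\mu_b}(\varphi_{ab})\le\cE_\mu(\varphi_{ab})\le C^sj_T(L,\mu)/T.
\]
For each $b$, apply Lemma \ref{lem:compare} to $\mu_b$, with $\ell=1$ and $H=K_t^{\mu_b}$. Bound the flow by \eqref{eq:flow} and \eqref{eq:pinsker}, and average over $b$. With $\bar\jmath=\sum_b\mu(p_b)\,j_t((u_i),\mu_b)$, the result is
\[
I(Z_i;X'\mid Z_{<i})\le\bar\jmath+C^s\sqrt{(t/T)\,j_T(L,\mu)\,\bar\jmath}.
\]

Conditionally on $Z_{<i}=b$, the pair $(X,Y_F)$ is an instance with another product prior of full support, and its posterior is $\mu_b$. Hence $\EE\bar\jmath\le\Theta(t)$. Summing over $i$ and taking expectations,
\[
J_T(L,F)\le s\,\Theta(t)+C^s\sqrt{(t/T)\,J_T(L,F)\,\Theta(t)}.
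\]
The lemma follows from $\sqrt{xy}\le(x+y)/2$.
\end{proof}

\paragraph{(3) Deleting the edges at a vertex.}
Let $v$ be the first entry of $L$. Let $F_v$ be the set of edges of $F$ that contain $v$, and put $F'=F\setminus F_v$. For $O\subseteq F_v$, form the list $L_O$ by appending to $L$ the vertices of each edge of $O$ and then deleting every occurrence of $v$.

\begin{lemma}\label{lem:star}
Let $O$ contain each $e\in F_v$ independently with probability $\eta'_e$. For $T\ge t\ge1$, $R\ge1$ and $|L|=s\ge1$,
\[
J_{RT}(L,F)\le\EE_O\,J_T(L_O,F')+C^sR^{-1/2}\big(\Theta(t)+1/t\big).
\]
\end{lemma}
\begin{proof}
Put $\mu=\mu^{F'}$, $\nu=\mu^F$ and $\ell(x)=\prod_{e\in F_v}\ell_e(Y_e\mid x_e)$. Then $\nu=\ell\mu/\mu(\ell)$. Given $Y_{F'}$, the vector $Y_{F_v}$ has density $\mu(\ell)$ with respect to $\rho=\prod_{e\in F_v}\rho_e$.

Under $\mu$ the label $X_v$ is independent of the others, so $E_v$ commutes with $K^\mu_T$. Let $H=K_T^\mu E_v$. A flow $G$ for $H$ is obtained by applying the flow of $K^\mu_T$ to $E_vf$ and adding $f-E_vf$ to its $v$-th coordinate. By \eqref{eq:flow},
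\begin{equation}\label{eq:flow2}
\int|Gf|^2d\mu\le2T\Var_\mu(K^\mu_TE_vf)+2\qquad\text{if }|f|\le1.
\end{equation}
Neither $H$ nor $G$ depends on $Y_{F_v}$.

Apply Lemma \ref{lem:compare} with $Z=Z_L$ and
\[
\varphi_a=K_{RT}^\nu\log\frac{K^\nu_{RT}p_a}{\nu(p_a)}.
\]
Its hypothesis holds by Jensen's inequality, and its left side is $j_{RT}(L,\nu)$. Average over $Y_F$ and use Cauchy--Schwarz. The density $\mu(\ell)$ cancels the factor $1/\mu(\ell)$, and we get
\begin{equation}\label{eq:three}
J_{RT}(L,F)\le I(Z_L;X''\mid Y_F)+\sum_a\big(\EE\,\cE_\nu(\varphi_a)\big)^{1/2}B_a^{1/2},\qquad B_a=\EE_{Y_{F'}}\iint\frac{|G(p_a\ell)|^2}{\ell}\,d\rho\,d\mu.
\end{equation}

\emph{The information term.} Given $X$ and $Y_{F'}$, the state $X''$ is independent of $(Z_L,Y_{F_v})$. By the chain rule,
\[
I(Z_L;X''\mid Y_F)\le I(Z_L,Y_{F_v};X''\mid Y_{F'}).
\]
Generate each $Y_e$, for $e\in F_v$, from its own noisy copies $Z_e$ as in Lemma \ref{lem:soft}. Let $U$ be any collection of the other copies and observations. Conditionally on $Y_{F'}$, inequality \eqref{eq:sdpi} gives $I(Y_e;X''\mid U)\le\eta'_eI(Z_e;X''\mid U)$. Equivalently,
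\[
I(U,Y_e;X'')\le(1-\eta_e')\,I(U;X'')+\eta'_e\,I(U,Z_e;X'').
\]
This is the erasure comparison of \cite{PW17}. Applying it to each edge in turn, we bound the information term by $\EE_O\,I(Z_L,(Z_e)_{e\in O};X''\mid Y_{F'})$.

The kernel $H$ first resamples $X_v$ and then applies $K_T^\mu$. So the copies of $X_v$ are independent of $X''$ and the remaining copies, and may be dropped. What is left is $\EE_OJ_T(L_O,F')$.

\emph{The energy term.} By \eqref{eq:test} and Lemma \ref{lem:split},
\begin{equation}\label{eq:en}
\EE\,\cE_\nu(\varphi_a)\le C^s\Theta(t)/(RT).
\end{equation}

\emph{The flow term.} Fix $x\in\cX^V$ and $e\in F_v$. Consider the Gram matrix of the functions $1$ and $\tau_e(\cdot\mid z)$, $z\in\cX^e$, with respect to the measure $d\rho_e/\ell_e(\cdot\mid x_e)$. Each $\tau_e(\cdot\mid z)$ has $\rho_e$-mean zero, and
\[
\frac1{\ell_e}=1-\frac{\tau_e}{\ell_e}=1-\tau_e+\frac{\tau_e^2}{\ell_e}.
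\]
So every entry of this matrix is within $\gamma_e/w$ of the corresponding entry of $\mathrm{diag}(1,0,\dots,0)$. By Lemma \ref{lem:soft}, the matrix is at most $\mathrm{diag}(1+C\eta_e,C\eta_e,\dots,C\eta_e)$ in the semidefinite order.

Write $\ell_e=1+\sum_z\tau_e(Y_e\mid z)\mathbf 1\{X_e=z\}$. For $O\subseteq F_v$ and $z=(z_e)_{e\in O}$, let $\mathbf 1_z$ be the indicator that $X_e=z_e$ for all $e\in O$. Since $G$ is linear,
\[
G(p_a\ell)(x)=\sum_{O\subseteq F_v}\sum_z\Big(\prod_{e\in O}\tau_e(Y_e\mid z_e)\Big)\,G(p_a\mathbf 1_z)(x).
\]
The vectors $G(p_a\mathbf 1_z)(x)$ do not depend on $Y_{F_v}$. The tensor product of the semidefinite inequalities therefore gives
\[
\int\frac{|G(p_a\ell)(x)|^2}{\ell(x)}\,d\rho\le e^{C\Lambda}\sum_{O\subseteq F_v}\Big(\prod_{e\in O}C\eta_e\Big)\sum_z|G(p_a\mathbf 1_z)(x)|^2.
\]
The function $E_v(p_a\mathbf 1_z)$ is bounded by $1$ and depends only on the labels in $L_O$, a list of length at most $s+r|O|$. So \eqref{eq:flow2}, \eqref{eq:pinsker} and Lemma \ref{lem:split} give
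\[
\EE\int|G(p_a\mathbf 1_z)|^2d\mu\le C^{s+|O|}\big(T\Theta(t)+1\big).
\]
There are at most $q^{r|O|}$ values of $z$, and $\sum_O\prod_{e\in O}C\eta_e\le e^{C\Lambda}$. Hence $B_a\le C^s(T\Theta(t)+1)$.

By this bound and \eqref{eq:en}, the sum in \eqref{eq:three} is at most $C^sR^{-1/2}(\Theta(t)+1/T)$, which proves the lemma.
\end{proof}

\paragraph{(4) Exploration and annealing.}

\begin{proof}[Proof of Theorem \ref{thm:glauber}]
Fix $t\ge1$, a prior, a set $F$ and a vertex $v$. Start from $J_{R^{k+1}t}((v),F)$ and apply Lemma \ref{lem:star} $k$ times, stopping early if the list becomes empty. The resulting random lists explore the cluster of $v$ under $\PP'$, restricted to $F$, one vertex at a time. Let $s_i$ be the length of the list after $i$ steps.

Given the past, the number of edges opened in one step is a sum of independent Bernoulli variables with mean at most $2\Lambda$. So $\EE\,C^{s_i}$ is bounded by a constant for $i\le k$, and $(\EE s_k^2)^{1/2}\le rk(2\Lambda+1)$. A processed vertex has lost all its edges, so it never returns to the list. Hence $s_k>0$ implies $|\cC_v|>k$. By Cauchy--Schwarz, \eqref{eq:k} and \eqref{eq:prime}, we get $\EE s_k\le1/8$.

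After $k$ steps the time parameter is $Rt$. Apply Lemma \ref{lem:split} to the final list, and take the supremum over the prior, $F$ and $v$. This gives
\[
\Theta(R^{k+1}t)\le\tfrac14\Theta(t)+CR^{-1/2}\big(\Theta(t)+1/t\big).
\]
The constant does not depend on $R$. Choose an integer $R\ge4$ with $CR^{-1/2}\le1/4$, and put $b=R^{k+1}$. Then
\[
\Theta(bt)+\frac1{bt}\le\frac12\Big(\Theta(t)+\frac1t\Big),\qquad\text{so}\qquad\Theta(b^j)\le2^{-j}(1+\log q).
\]

Now write $\mu_i=\mu^{F_i}$, and let $P_i=\mathrm{Id}-\cL/n$ be a Glauber step for $\mu_i$. The density $h_i=d\mu_{i-1}/d\mu_i$ depends only on the labels in the $i$-th edge, and is at most $q^r/w$. Let $T\ge t=b^j$. The spectrum of $\cL$ lies in $[0,n]$, where $(1-\lambda/n)^{2nT}\le(1+t\lambda)^{-1}$. So \eqref{eq:pinsker} and Lemma \ref{lem:split} give
\[
\EE\,\TV(\mu_{i-1}P_i^{nT},\mu_i)\le\big(\EE\Var_{\mu_i}(K_t^{\mu_i}h_i)\big)^{1/2}\le C\,\Theta(t)^{1/2}\le C2^{-j/2}.
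\]
Markov kernels contract total variation, so the errors of the $m$ stages add up to at most $Cm2^{-j/2}$. This is at most $\varepsilon$ for some $j=O(\log(2m/\varepsilon))$, and then $b^j\le(2m/\varepsilon)^C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hard}}

We use supercritical clusters as the wires of a circuit that multiplies the secret by the LPN matrix. The following percolation lemma is proved in Appendix \ref{app}. Put $M=N^3$.

\begin{lemma}\label{lem:grid}
Let $\cG$ and $\eta$ be as in Theorem \ref{thm:hard}. In polynomial time one can sample a graph $G\in\cG$ partitioned into cells $B_{ij}$, for $1\le i\le M$ and $0\le j\le N+1$, together with special edges $e_i$ between $B_{iN}$ and $B_{i,N+1}$. Edges lie within cells or between cells that are adjacent in the $(i,j)$ grid. For $\eta$-percolation on $G$, an efficient rule selects a main open cluster within each cell so that, with probability $1-o(1)$:
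\begin{enumerate}
\item[(a)] the main clusters of any two adjacent cells are nonempty, and are connected within the union of the two cells;
\item[(b)] at least $N^2$ indices $i$ are good, meaning that $e_i$ is open and joins two main clusters.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Take $M$ LPN samples with vectors $a_i$. Put $t_{ij}=a_{i1}+\dots+a_{ij}$, with $t_{i0}=0$. Write labels as $x=(x',x'')$, with all arithmetic modulo $2$.

\emph{The channels.} Assign a linear map $\chi_e$ to each edge as follows.
\begin{itemize}
\item Within a cell, and between cells that both lie in row $0$ or both lie in row $N+1$, let $\chi_e(x)=x$.
\item Between $B_{ij}$ and $B_{i+1,j}$, for $1\le j\le N$, let $\chi_e(x)=x'$.
\item Between $B_{ij}$ and $B_{i,j+1}$, for $0\le j<N$, let $\chi_e(x)=x''+t_{ij}x'$.
\item On $e_i$ let $\chi_e(x)=x''+t_{iN}x'$. On the other edges between rows $N$ and $N+1$, let $\chi_e=0$.
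\end{itemize}
The edge $e=uv$ is erased with probability $1-\eta$. Otherwise it is open and reports $\chi_e(X_u+X_v)$, with Bernoulli$(1/10)$ noise added if $e$ is special. Because of the erasure, $\eta_e\le\eta$.

\emph{Simulating an instance.} Let $\Phi(s)$ be the labelling that is $(0,0)$ in rows $0$ and $N+1$, and on the other cells $B_{ij}$ equals
\[
\Big(s_j,\ t_{ij}s_j+\sum_{l\le j}a_{il}s_l\Big).
\]
Direct substitution shows that $\chi_e(\Phi_u+\Phi_v)$ vanishes on nonspecial edges and equals $\langle a_i,s\rangle$ on $e_i$.

Draw a uniform labelling $U$. Then $X=U+\Phi(s)$ is uniform and independent of the graph and the channels. We can generate its observations without knowing $s$: compute $\chi_e(U_u+U_v)$ on every edge, add the $i$-th LPN bit on $e_i$, and apply the erasures.

\emph{Reading the secret.} Choose a vertex $v_j$ in the main cluster of $B_{1j}$. For a labelling $x$, put $\sigma(x)=(x'_{v_j}+x'_{v_{N+1}})_{1\le j\le N}$, so that $\sigma(\Phi(s))=s$. Run the sampler to obtain $\widehat X$, and output $\sigma(\widehat X+U)$.

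We may couple $\widehat X$ with an exact posterior sample $\widetilde X$ so that they agree with probability at least $1/2$. It therefore suffices to show that $\Xi=X+\widetilde X$ satisfies $\sigma(\Xi)=0$ with probability $1-o(1)$.

Assume (a) and (b). On each open nonspecial edge, $\chi_e(\Xi_u+\Xi_v)=0$. So $\Xi$ takes a constant value $\xi_{ij}$ on the main cluster of $B_{ij}$, and $\xi_{ij}$ is constant along row $0$ and along row $N+1$. Adding a constant to $\Xi$, we may assume that it vanishes on the main clusters of row $N+1$.

For $1\le j\le N$, the value $d_j=\xi'_{ij}$ does not depend on $i$, and $d=(d_1,\dots,d_N)=\sigma(\Xi)$. Put $d_0=\xi''_{i0}$ and $\zeta_{ij}=\xi''_{ij}+t_{ij}\xi'_{ij}$. The constraints between consecutive rows give
\[
\zeta_{i0}=d_0,\qquad\zeta_{i,j+1}=\zeta_{ij}+a_{i,j+1}d_{j+1}\quad(0\le j<N).
\]
So on each good special edge, $\chi_{e_i}(\Xi_u+\Xi_v)=\zeta_{iN}=d_0+\langle a_i,d\rangle$.

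With probability $1-o(1)$, the labelling $X$ disagrees with at most $1/8$ of the observations on good special edges. The same holds for $\widetilde X$, since $(\widetilde X,Y)$ has the law of $(X,Y)$. Thus $d_0+\langle a_i,d\rangle=1$ for at most $1/4$ of the good indices.

The set of good indices is independent of the $a_i$ and has size at least $N^2$. By Hoeffding's inequality and a union bound, the probability that some $(d_0,d)$ with $d\ne0$ has this property is at most $2^{N+1}e^{-N^2/8}$. Hence $d=0$ with probability $1-o(1)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:grid}}\label{app}

Put $h=2\lceil\log^2N\rceil$. In both constructions we verify two facts. First, each adjacent pair of cells satisfies (a) except with probability $e^{-\Omega(h)}$. Second, each index is good with probability at least $h^{-O(1)}$, independently of the other indices. A union bound then gives (a), and a Chernoff bound gives (b).

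\subsection{The lattice}
Let the cells be cubes of side $h$, arranged in a two-dimensional array. Choose $e_i$ uniformly among the $h^{d-1}$ edges between its two cells.

We use the following fact \cite{PP}, \cite[Section 7.4]{Gri}. For $\eta>p_c(\ZZ^d)$, with probability $1-e^{-\Omega(h)}$ a cube of side $h$ has exactly one open cluster of diameter at least $h/4$, and this cluster meets every face. It is the main cluster. If this event fails, the main cluster is empty.

Apply this fact to two adjacent cells and to the cube halfway between them. Each of the two main clusters contains a path of diameter at least $h/4$ inside the middle cube. So they are connected within the union of the cells.

Some vertex of the face of $B_{iN}$ next to $B_{i,N+1}$ belongs to the main cluster with probability at least $1/(2h^{d-1})$. The same holds, independently, for its mirror image in $B_{i,N+1}$. Hence $i$ is good with probability at least $\eta/(4h^{3d})$. These events involve disjoint sets of edges for different $i$.

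\subsection{Graphs of maximum degree $\Delta$}
Choose $\alpha>0$ such that $p=(1-\alpha)\eta>1/(\Delta-1)$. Start each cell as an independent uniformly random $\Delta$-regular graph on $h$ vertices. Remove each of its edges with probability $\alpha$. Give each removed edge one of the four grid directions at random, and give both of its endpoints a stub in that direction.

Join the facing stubs of adjacent cells by a uniformly random maximum matching, and merge parallel edges. The degrees remain at most $\Delta$. Choose $e_i$ uniformly among the edges between its two cells, if there are any. The main cluster is the largest open cluster of the cell.

Inside a cell, the open edges form $p$-percolation on the random regular graph. There is $\theta>0$ such that the main cluster has at least $\theta h$ vertices with probability $1-e^{-\Omega(h)}$. This follows from the exponential concentration of the giant component \cite[Theorem 2]{BR}, applied to the degree sequence of the open subgraph.

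Exploring such a cluster from one of its vertices examines at least $\lfloor\theta h\rfloor-1$ incident edges, whose states are independent. By a Chernoff bound and a union bound over the starting vertex, the main cluster is incident to $\Omega(h)$ non-open edges of the original regular graph, except with probability $e^{-\Omega(h)}$.

Given the open edges, each non-open edge is independently a removed edge of any specified direction with probability $\alpha/(4(1-p))$. So, with the same exceptional probability, the main cluster owns $\Omega(h)$ of the at most $\Delta h$ stubs in each direction.

The number of matched pairs of stubs that join two adjacent main clusters is then hypergeometric with mean $\Omega(h)$. Except with probability $e^{-\Omega(h)}$, these pairs give $\Omega(h)$ distinct edges, and at least one of them is open. This proves the first fact. It also shows that $i$ is good with probability at least $1/(2\Delta h)$. That event depends only on the two cells of $e_i$ and the edges between them, so it is independent for different $i$. \qed

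\end{document}
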